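\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\bt}{\mathbb{N}^{<\mathbb{N}}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\wf}{\mathrm{WF}}
\newcommand{\ana}{\mathbf{\Sigma}^1_1}
\newcommand{\sbs}{\mathrm{SB}}
\newcommand{\bas}{\mathrm{BASIS}}
\newcommand{\fdd}{\mathrm{FDD}}
\newcommand{\cbap}{\mathrm{CBAP}}
\newcommand{\bap}{\mathrm{BAP}}
\newcommand{\xx}{\mathfrak{X}}

\begin{document}

\title[The class of spaces with a basis]{The class of Banach spaces with a
Schauder basis is complete analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity of the class of spaces with a Schauder basis in the
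standard Borel space of separable Banach spaces. The class is $\ana$-complete, and
so it is not Borel. The same is true for the spaces with a finite-dimensional
decomposition and for the spaces with the commuting bounded approximation property.
Completeness occurs already among the subspaces of one space with separable dual.
It follows that every co-analytic condition which is necessary for the existence of
a basis is satisfied by a space having the bounded approximation property but not
its commuting version. We also obtain a Borel family of spaces, each with a basis,
for which bases cannot be selected in a Borel way.
\end{abstract}

\maketitle


\section{Introduction}

A Banach space with a Schauder basis has a finite-dimensional decomposition (FDD).
An FDD gives the commuting bounded approximation property (CBAP), and this gives
the bounded approximation property (BAP). P. Enflo \cite{E} found a separable space
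without the approximation property, and S. J. Szarek \cite{Sza} found a space with
an FDD and no basis. P. G. Casazza and N. J. Kalton \cite{CK} proved that a
separable space has the CBAP exactly when it has the metric approximation property
in some equivalent norm. The subject is surveyed in \cite{Ca}.

These results leave open whether the existence of a basis can be recognized by any
countable procedure applied to the norm. The question becomes precise in the
standard Borel space $\sbs$ of separable Banach spaces, introduced by B. Bossard
\cite{Bos}. The four properties define classes
\[ \bas\subseteq\fdd\subseteq\cbap\subseteq\bap\subseteq\sbs. \]
The class $\bas$ is analytic, and it is a well-known problem of the theory whether
it is Borel (see \cite{Bos}, \cite{Do2} and \cite{Go} for background).
G. Ghawadrah proved that $\bap$ is Borel \cite{Gh2}, and that so is the class of
spaces with the $\pi$-property \cite{Gh1}. In the other direction, Bossard showed
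that the isomorphism class of Pe{\l}czy\'nski's universal space is not Borel, and
O. Kurka \cite{Ku} did the same for $c_0$. Recently B. M. Braga and K. Beanland
\cite{BB} studied the class of spaces containing a given space complementably,
without assuming that the given space has a basis. Our main result settles the
problem for $\bas$, and also for the two intermediate classes.
\bigskip

\noindent \textbf{Theorem A.} \textit{There exist a Banach space $\xx$ with
separable dual and a Borel map assigning to every tree $T$ on $\nn$ a complemented
subspace $X_T$ of $\xx$ with the BAP, such that the following hold.
\begin{enumerate}
\item[(1)] If $T$ is ill-founded, then $X_T$ has a Schauder basis.
\item[(2)] If $T$ is well-founded, then $X_T$ fails the CBAP.
\end{enumerate}
Consequently, the classes $\bas$, $\fdd$ and $\cbap$ are $\ana$-complete.}
\bigskip

The proof has a parallel in the work of P. Dodos \cite{Do1} on separable
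Rosenthal compacta. There a sequence is studied through the limits of its pointwise
convergent subsequences. Completeness is obtained from a copy of $\bt$, supplied by
a lemma of A. Krawczyk, in which well-founded trees produce no new limit while
infinite branches do. A boundedness argument is used to exclude Borel
approximations, as in Theorem C below. We consider the partial sum projections of a basis of
a space $Y$. Their limit along a subsequence induces a projection on $Y^{**}/Y$.
We take $X_T=X\oplus U_T$, where $X$ is fixed and $U_T$ is a tree sum of the kind
used in \cite{Bos} and \cite{AD}. A well-founded tree adds nothing to $X^{**}/X$,
and this quotient will carry no projection of the required type. An infinite branch
adds a summand which is large enough to produce a basis.

The classical counterexamples cannot play the role of $X$. The failure of the BAP
survives the addition of any summand, while a space with an FDD acquires a basis
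when a suitable reflexive space is added. Most of the paper is therefore spent on
the following ingredient.
\bigskip

\noindent \textbf{Theorem B.} \textit{There exists a Banach space $X$ with the BAP
and with separable second dual such that $X\oplus Y$ fails the CBAP for every
separable reflexive space $Y$.}
\bigskip

\noindent The case $Y=\{0\}$ separates the BAP from the CBAP, a matter raised in
\cite{CK}. What we need is the stability under reflexive summands. The space $X$
is a subspace of a James sum, as in \cite{Li} and \cite{Be}. It is built over a
reflexive space assembled from incomparable subspaces of the space of W. T. Gowers
and B. Maurey \cite{GM}.

We give two applications. The first says that no Borel, or even co-analytic,
necessary condition for the existence of a basis implies as much as the CBAP.
\bigskip

\noindent \textbf{Theorem C.} \textit{Let $\mathcal{C}\subseteq\sbs$ be co-analytic
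with $\bas\subseteq\mathcal{C}$. Then $\mathcal{C}$ contains uncountably many
pairwise non-isomorphic spaces which have separable dual, have the BAP and fail
the CBAP.}
\bigskip

The codings in \cite{Do1} rest on a theorem of G. Debs \cite{De}, by which
convergent subsequences in a Rosenthal compact can be selected in a Borel way. The
second application shows that there is no such selection principle for bases.
\bigskip

\noindent \textbf{Proposition D.} \textit{There exists a compact set $K$ of trees
such that $X_T$ has a Schauder basis for every $T\in K$, but no Borel map
$K\to\xx^\nn$ assigns to every $T\in K$ a Schauder basis of $X_T$.}


\section{Preliminaries}

Banach spaces are real, subspaces are closed and operators are bounded and linear.
We let $\nn=\{0,1,\dots\}$, and $[\nn]$ is the Polish space of its infinite subsets.
Our general references are \cite{Ke} and \cite{LT}.

The set $\sbs$ of subspaces of $C(2^\nn)$ carries the Effros--Borel structure,
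generated by the sets $\{Y:Y\cap O\neq\varnothing\}$ with $O$ open. The map sending
a sequence to its closed linear span is Borel, and isomorphism classes are analytic
\cite{Bos}. An analytic set is $\ana$-complete if every analytic subset of a Polish
space is its preimage under some Borel map.
\bigskip

\noindent \textbf{Trees.} We order $\bt$ by extension $\sqsubseteq$ and write $|t|$
for the length of $t$. The trees on $\nn$ form a closed subset $\tr$ of $2^{\bt}$.
We write $\wf$ for the set of well-founded trees and $o(T)$ for the order of
$T\in\wf$. The set $\tr\setminus\wf$ is $\ana$-complete. The boundedness theorem
states that $o$ is bounded below $\omega_1$ on every analytic subset of $\wf$
(see \cite{Ke}, 27.1 and 31.2).
\bigskip

\noindent \textbf{Approximation properties.} An \textit{approximating sequence} on
a separable space is a sequence $(R_n)_n$ of finite rank operators converging
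pointwise to the identity. It is automatically bounded. The space has the BAP if it
has an approximating sequence, and the CBAP if it has one whose terms commute. It
has an FDD if it has one with $R_nR_m=R_{\min\{n,m\}}$ for all $n,m$. It has a
basis if, in addition, one can take $R_0=0$ and every $R_{n+1}-R_n$ of rank at most
one. If the blocks of an FDD have bases with uniformly bounded constants, then the
concatenation of these bases is a basis of the space.

\begin{lem}\label{analytic}
The classes $\bas$, $\fdd$ and $\cbap$ are analytic.
\end{lem}
\begin{proof}
An approximating sequence on $Y\in\sbs$ can be described by a sequence $(y_i)_i$
with closed span $Y$, integers $c$ and $k_n$, and reals $a^n_{ij}$, subject to two
conditions. The assignment $y_i\mapsto\sum_{j\leq k_n}a^n_{ij}y_j$ must extend to
an operator $R_n$ of norm at most $c$, and $R_ny_i\to y_i$ for every $i$. Every
approximating sequence has such a description, since we may list among the $y_i$
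a basis of each $R_n(Y)$. These conditions are Borel in $Y$ and the data, and so
are the additional algebraic conditions defining the three classes.
\end{proof}

We call an operator \textit{boundedly approximable} if it is the limit, in the weak
operator topology, of a bounded net of finite rank operators. Such operators are
stable under linear combinations and under composition with arbitrary operators on
either side. A convex set has the same closure in the weak and the strong operator
topologies. Hence a space whose identity is boundedly approximable has the
approximation property.
\bigskip

\noindent \textbf{Hereditarily indecomposable spaces.} An operator is strictly
singular if it is not an isomorphism on any infinite-dimensional subspace. These
operators form an operator ideal. If an operator is not an isomorphism on any
subspace of finite codimension, then it has arbitrarily small norm on suitable
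infinite-dimensional subspaces (\cite{LT}, Vol.~I, 2.c.4). In particular, given
$\delta>0$ and finitely many strictly singular operators on an infinite-dimensional
space, there is an infinite-dimensional subspace on which all of them have norm at
most $\delta$.

An infinite-dimensional space is hereditarily indecomposable (HI) if none of its
subspaces is the topological direct sum of two infinite-dimensional subspaces. We
shall use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item[(i)] \textup{(Gowers--Maurey \cite{GM})} There is a reflexive HI space
$X_{GM}$ with a basis such that
$\|\sum_{i=1}^n x_i\|\geq \sum_{i=1}^n\|x_i\|/\log_2(n+1)$ for all successive
blocks $x_1,\dots,x_n$.
\item[(ii)] \textup{(Gowers--Maurey \cite{GM})} No HI space is isomorphic to a
proper subspace of itself.
\item[(iii)] \textup{(Szankowski \cite{Sz}; see \cite{LT}, Vol.~II, 1.g.6)} If all
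subspaces of a Banach space have the approximation property, then the space has
type $p$ for every $p<2$.
\item[(iv)] \textup{(Ferenczi--Rosendal \cite{FR})} An infinite-dimensional Banach
space without minimal subspaces contains a tight basic sequence.
\end{enumerate}
\end{thm}

In (iv), an infinite-dimensional space is \textit{minimal} if it embeds into all of
its infinite-dimensional subspaces. A basic sequence $(e_n)_n$ is \textit{tight} if
for every infinite-dimensional space $Y$ there are intervals $I_0<I_1<\dots$ of
$\nn$ such that, for every $L\in[\nn]$, the space $Y$ does not embed into the
closed span of $\{e_n:n\notin\bigcup_{i\in L}I_i\}$.

The next lemma collects standard consequences of the HI property.

\begin{lem}\label{hi}
Let $E$ be an HI space.
\begin{enumerate}
\item[(i)] An operator defined on $E$ is either strictly singular or an isomorphism
on a subspace of finite codimension.
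\item[(ii)] If $Y_0,\dots,Y_N$ are infinite-dimensional subspaces of $E$ and
$\delta>0$, then some unit vector of $E$ is at distance less than $\delta$ from
every $Y_l$.
\item[(iii)] If $S:E\to E$ and $S^2-S$ is strictly singular, then $S$ or $S-I$ is
strictly singular.
\item[(iv)] If $E$ fails the approximation property, then every boundedly
approximable operator $S:E\to E$ is strictly singular.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Suppose that $S$ satisfies neither alternative. Then $S$ is bounded below by
some $c>0$ on an infinite-dimensional subspace $Y$, and has norm at most $c/2$ on
an infinite-dimensional subspace $Y'$. The unit spheres of $Y$ and $Y'$ are at
distance at least $c/(2\|S\|)$. So $Y+Y'$ is a topological direct sum, which is
impossible.

(ii) By (i), the quotient maps $E\to E/Y_l$ are strictly singular. Hence they all
have norm less than $\delta$ on a common infinite-dimensional subspace.

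(iii) Otherwise, by (i), both $S$ and $S-I$ are isomorphisms on subspaces of finite
codimension, and then so is their product.

(iv) Suppose not. By (i), $S$ has finite-dimensional kernel and closed range. If
$S(E)$ had infinite codimension, we could choose a subspace $F$ with
$F\cap S(E)=\{0\}$ and $\dim F=\dim\ker S$. Then $E$ would be isomorphic to its
proper subspace $S(E)+F$, contrary to Theorem \ref{known}(ii). So $S$ is Fredholm,
and $I-S'S$ has finite rank for some operator $S'$. Thus $I$ is boundedly
approximable, a contradiction.
\end{proof}


\section{Limits of approximating sequences}

In this section we reduce Theorem B to a statement about reflexive spaces.

\begin{defn}
A reflexive pair $(W,V)$ consists of a separable reflexive space $W$ and a subspace
$V$ of $W$. Let $q:W\to W/V$ be the quotient map.
\begin{enumerate}
\item[(i)] A cut-off for the pair is an operator $A:W\to V$ for which there are
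finite rank operators $B_n:V\to V$ with $B_nv\to v-Av$ for every $v\in V$.
\item[(ii)] A projection $P:W\to W$ splits the pair if the operators
$(I-P)|_V:V\to W$ and $qP:W\to W/V$ are boundedly approximable.
\end{enumerate}
\end{defn}

Both notions describe a projection onto $V$ up to boundedly approximable errors.
The essential difference is that a cut-off need not be idempotent.

\begin{prop}\label{transfer}
Let $(W,V)$ be a reflexive pair with a cut-off. Then there exists a space $X$ with
the BAP and with separable second dual which has the following property. If
$X\oplus Y$ has the CBAP for some separable reflexive space $Y$, then some
projection splits $(W,V)$.
\end{prop}

For the rest of the section we fix $W$, $V$, $A$ and $(B_n)_n$ as above.

\subsection{The space $X$}

Choose finite-dimensional subspaces $\{0\}=E_0\subseteq E_1\subseteq\dots$ of $W$,
with dense union, such that
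\begin{equation}\label{en}
A(E_n)+B_n(V)\subseteq E_{n+1}\quad\text{for every } n.
\end{equation}
Let $Z$ be the Banach space of all sequences $z=(z_n)_n$ with $z_n\in E_n$ and
\[ \|z\|=\sup_{n_0<\dots<n_r}\Big(\sum_{i<r}\|z_{n_{i+1}}-z_{n_i}\|^2\Big)^{1/2}
<\infty. \]
This is a James sum in the sense of \cite{Be}. Since $z_0=0$, we have
$\|z_n\|\leq\|z\|$. For $w\in E_{n+1}$ let $\sigma_nw\in Z$ be the sequence equal
to $0$ at the indices $k\leq n$ and to $w$ at the indices $k>n$. Its norm is
$\|w\|$. We define finite rank operators on $Z$ by
\[ S_nz=(z_0,\dots,z_n,z_n,z_n,\dots),\qquad
D_nz=S_nz-\sigma_nz_n=(z_0,\dots,z_n,0,0,\dots). \]
Then $\|S_n\|\leq1$ and $\|D_n\|\leq2$.

The number $\|z-S_nz\|$ is the supremum defining $\|z\|$, restricted to systems
with $n_0\geq n$. It tends to $0$, since otherwise we could concatenate successive
systems and get $\|z\|=\infty$. So $S_nz\to z$, and the limit
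$z_\infty=\lim_nz_n$ exists in $W$. Moreover,
\begin{equation}\label{onto}
\text{every } w\in W \text{ equals } z_\infty \text{ for some } z\in Z
\text{ with } \|z\|\leq2\|w\|.
\end{equation}
To see this, write $w=\sum_iw_i$ with $w_i\in E_{n_i+1}$ and
$\sum_i\|w_i\|\leq2\|w\|$, and take $z=\sum_i\sigma_{n_i}w_i$. We set
\[ X=\{x\in Z: x_\infty\in V\}. \]
This is a separable Banach space containing all finitely supported members of $Z$.

\begin{lem}\label{hasbap}
The space $X$ has the BAP.
\end{lem}
\begin{proof}
For $x\in X$ the vector $Ax_n+B_nx_\infty$ lies in $E_{n+1}\cap V$, by (\ref{en}).
Hence
\[ R_nx=D_nx+\sigma_n(Ax_n+B_nx_\infty) \]
defines a finite rank operator on $X$. As $x_n\to x_\infty$ and
$B_nx_\infty\to x_\infty-Ax_\infty$, we get
\[ \|R_nx-S_nx\|=\|Ax_n+B_nx_\infty-x_n\|\to0. \]
Since $S_nx\to x$ in $Z$, it follows that $R_nx\to x$.
\end{proof}

\subsection{The second dual}

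For $n\in\nn\cup\{\infty\}$ and $x\in X$ let $c_nx=x_n$. The spaces $E_n$ and $V$
are reflexive, so these operators extend to weak*-to-weak continuous operators
\[ c_n:X^{**}\to E_n\quad(n\in\nn),\qquad c_\infty:X^{**}\to V \]
of norm at most one. By Goldstine's theorem, $(c_n\xi)_{n\in\nn}$ belongs to $Z$
for every $\xi\in X^{**}$. We may therefore define an operator $\pi:X^{**}\to W$,
which measures the jump at infinity, by
\[ \pi\xi=\lim_nc_n\xi-c_\infty\xi. \]

\begin{lem}\label{bidual}
The following hold.
\begin{enumerate}
\item[(i)] Every $\xi\in X^{**}$ is determined by the vectors $c_n\xi$,
$n\in\nn\cup\{\infty\}$.
\item[(ii)] The operator $\pi$ is onto and its kernel is $X$. In particular,
$X^{**}$ is separable.
\item[(iii)] There is an operator $j:V\to X^{**}$ with $c_\infty jv=v$ and
$\pi jv=-v$ for every $v\in V$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $y^1,\dots,y^m$ be vectors in the unit ball of $X$, supported on successive
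finite intervals $J_1<\dots<J_m$. Consider the increments of $y^1+\dots+y^m$ along
a system $n_0<\dots<n_r$. For each $i$, the squared norms of the increments with
both ends in $J_i$ add up to at most $1$. Every other non-zero increment enters or
leaves some $J_i$. There are at most $2m$ of these, each of norm at most $2$. Hence
$\|y^1+\dots+y^m\|\leq3\sqrt m$.

Fix $f\in X^*$. Let $\ee_n$ be the norm of $f$ on the finitely supported vectors
vanishing at all indices $k\leq n$. The sequence $(\ee_n)_n$ is non-increasing. If
it stayed above some $\ee>0$, we could choose $y^1,\dots,y^m$ as above with
$f(y^i)>\ee$, and get $m\ee\leq3\|f\|\sqrt m$ for all $m$. So $\ee_n\to0$. For
$n<m$ we have $\|f\circ D_m-f\circ D_n\|\leq4\ee_n$, and so $(f\circ D_n)_n$
converges in norm to some $g\in X^*$.

If $x_\infty=0$, then $D_nx\to x$ and $f(x)=g(x)$. By (\ref{onto}), $c_\infty$ maps
$X$ onto $V$. Therefore $f-g=\phi\circ c_\infty$ for some $\phi\in W^*$. Each
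$f\circ D_n$ is a sum of functionals $\phi_k\circ c_k$ with $k\leq n$ and
$\phi_k\in W^*$. Thus the functionals $\phi\circ c_n$, where $\phi\in W^*$ and
$n\in\nn\cup\{\infty\}$, span a dense subspace of $X^*$. As
$\xi(\phi\circ c_n)=\phi(c_n\xi)$, part (i) follows.

(ii) Clearly $\pi$ vanishes on $X$. If $\pi\xi=0$, then $x=(c_n\xi)_{n\in\nn}$
belongs to $X$ and $x_\infty=c_\infty\xi$, so $\xi=x$ by (i). Now let $z\in Z$, and
let $\xi$ be a weak* cluster point of the bounded sequence $(D_nz)_n$ of $X$. Then
$c_n\xi=z_n$ for $n\in\nn$ and $c_\infty\xi=0$. So $\pi\xi=z_\infty$, and $\pi$ is
onto by (\ref{onto}).

(iii) Given $v\in V$, pick $x\in X$ with $x_\infty=v$ and $\|x\|\leq2\|v\|$. Let
$jv$ be a weak* cluster point of $(x-D_nx)_n$. Then $\|jv\|\leq6\|v\|$,
$c_\infty jv=v$ and $c_njv=0$ for $n\in\nn$. By (i), these equalities determine
$jv$, and so $j$ is linear.
\end{proof}

\subsection{The limit projection}

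We can now finish the proof. The passage from a commuting approximating sequence
to a projection on the second dual is a known device (see \cite{GK}).

\begin{proof}[Proof of Proposition \ref{transfer}]
By Lemmas \ref{hasbap} and \ref{bidual}, $X$ has the BAP and $X^{**}$ is separable.
Let $Y$ be separable and reflexive, and let $(R_n)_n$ be a commuting approximating
sequence on $\tilde X=X\oplus Y$. We have $\tilde X^{**}=X^{**}\oplus Y$. Extend
$\pi$ and all the $c_n$ by zero on $Y$. Then $\pi:\tilde X^{**}\to W$ is onto with
kernel $\tilde X$.

The spaces $\tilde X^*$ and $\tilde X^{**}$ are separable. A diagonal argument
gives $L\in[\nn]$ such that
\[ \Phi\xi=w^*\text{-}\lim_{n\in L}R_n^{**}\xi \]
exists for every $\xi\in\tilde X^{**}$. The operator $\Phi$ is the identity on
$\tilde X$. Each $R_m^{**}$ is weak* continuous and has range in $\tilde X$, so
\[ R_m^{**}\Phi\xi=w^*\text{-}\lim_{n\in L}R_m^{**}R_n^{**}\xi
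=\lim_{n\in L}R_n(R_m^{**}\xi)=R_m^{**}\xi. \]
Letting $m\to\infty$ in $L$, we get $\Phi^2=\Phi$.

Since $I-\Phi$ vanishes on $\ker\pi$, there is an operator
$\Lambda:W\to\tilde X^{**}$ with $\Lambda\pi=I-\Phi$. Put $P=\pi\Lambda$. Then
$P\pi=\pi(I-\Phi)$, and so $P^2\pi=P\pi$. Hence $P$ is a projection on $W$. We
claim that it splits the pair.

By the definition of $\pi$,
\[ P=B-c_\infty\Lambda,\qquad\text{where } Bw=\lim_nc_n\Lambda w. \]
For $n\in\nn$ the operator $c_n\Lambda$ has finite rank and norm at most
$\|\Lambda\|$, so $B$ is boundedly approximable. As $c_\infty$ takes values in $V$,
we have $qP=qB$. Thus $qP$ is boundedly approximable. Next, for $v\in V$,
Lemma \ref{bidual}(iii) gives
\[ -c_\infty\Lambda v=c_\infty\Lambda\pi jv=c_\infty(I-\Phi)jv=v-c_\infty\Phi jv. \]
It follows that $(I-P)|_V=c_\infty\Phi j-B|_V$. Since $c_\infty$ is weak*-to-weak
continuous, $c_\infty\Phi j$ is the limit in the weak operator topology of the
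bounded sequ$(c_\infty R_n^{**}j)_{n\in L}$ of finite rank operators. So
$(I-P)|_V$ is boundedly approximable too.
\end{proof}


\section{A pair which does not split}

\subsection{Incomparable subspaces}

If $(e_n)_n$ is a basis of a space $H$ and $u\in[\nn]$, we write $H_u$ for the
closed span of $\{e_n:n\in u\}$. The use of Baire category in the next lemma
follows V. Ferenczi and G. Godefroy \cite{FG}.

\begin{lem}\label{antichain}
There exist a reflexive HI space $H$ with a basis, a subspace $G$ of $H$ failing
the approximation property, and sets $u_1,u_2,\ldots\in[\nn]$ such that every
operator between two different terms of the list $G,H_{u_1},H_{u_2},\dots$ is
strictly singular.
\end{lem}
\begin{proof}
A minimal space embeds into its hyperplanes. So, by Theorem \ref{known}(ii),
$X_{GM}$ has no minimal subspace. By Theorem \ref{known}(iv), it has a subspace $H$
with a tight basis $(e_n)_n$.

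Write $Y\preceq Y'$ if a finite-codimensional subspace of $Y$ embeds into $Y'$. For
any intervals $I_0<I_1<\dots$, the sets $v\in[\nn]$ which miss infinitely many of
them form a comeager set. By tightness, an infinite-dimensional space $Y$ embeds
into $H_v$ only for a meager set of $v$. The finite-codimensional subspaces of $Y$
have countably many isomorphism types. Hence
\begin{equation}\label{meager}
\{v\in[\nn]:Y\preceq H_v\}\ \text{ is meager.}
\end{equation}
We have $H_u\preceq H_v$ if and only if some tail of $(e_n)_{n\in u}$ is equivalent
to a sequence in $H_v$. This relation is analytic, so it has the Baire property. By
(\ref{meager}) and the Kuratowski--Ulam theorem, the set
\[ \Omega=\big\{v\in[\nn]:\{u:H_u\preceq H_v\}\text{ is meager}\big\} \]
is comeager.

Pick $u_0\in\Omega$. The space $H_{u_0}$ contains normalized sequences arbitrarily
close to block sequences of $X_{GM}$. By the estimate in Theorem \ref{known}(i), it
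has no type $p>1$. By Theorem \ref{known}(iii), it has a subspace $G$ failing the
approximation property. Now choose $u_1,u_2,\ldots\in\Omega$ recursively so that
\[ G\not\preceq H_{u_m},\qquad H_{u_i}\not\preceq H_{u_m},\qquad
H_{u_m}\not\preceq H_{u_i}\qquad(0\leq i<m). \]
Each step excludes only a meager set. Since $G\subseteq H_{u_0}$, we also have
$H_{u_m}\not\preceq G$ for $m\geq1$. Lemma \ref{hi}(i) completes the proof.
\end{proof}

\subsection{The main result}

We join two copies of $G$ by longer and longer chains of the spaces $H_{u_m}$. A
cut-off can decrease slowly from $1$ to $0$ along each chain, but a projection has
to jump somewhere.

\begin{prop}\label{pair}
There exists a reflexive pair which has a cut-off and is not split by any
projection.
\end{prop}
\begin{proof}
Let $H$, $G$ and $(u_m)_{m\geq1}$ be given by Lemma \ref{antichain}. Enumerate the
spaces $H_{u_m}$, using each once, as $H_{N,k}$ with $N\geq2$ and $0<k<N$. Put
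$H_{N,0}=H_{N,N}=G$. Let $W_N=H_{N,0}\times\dots\times H_{N,N}$ with the norm
\[ \|(w_0,\dots,w_N)\|=\max_{k\leq N}\|w_k\|+N\max_{k<N}\|w_{k+1}-w_k\|, \]
where the differences are taken in $H$. Let $W$ be the $\ell_2$-sum of the spaces
$W_N$, $N\geq2$. It is separable and reflexive. We write $w_{N,k}$ for the
coordinates of $w\in W$ and set
\[ V=\{w\in W:w_{N,N}=0\text{ for every }N\}. \]

Define $A:W\to V$ by $(Aw)_{N,k}=(1-k/N)w_{N,k}$. The multipliers lie in $[0,1]$
and consecutive ones differ by $1/N$, so $\|A\|\leq2$. For the same reason
$\|I-A\|\leq2$. Let $(Q_n)_n$ be the basis projections of $H$, and for $v\in V$ put
\[ (B_nv)_{N,k}=\tfrac kN\,Q_nv_{N,k}\ \text{ if }N\leq n,\qquad
(B_nv)_{N,k}=0\ \text{ if }N>n. \]
The coordinates with $k=0$ or $k=N$ are zero, and $Q_n$ preserves every $H_u$. So
$B_n$ is a finite rank operator from $V$ to $V$, with $\|B_n\|\leq2\|Q_n\|$. We
have $B_nv\to v-Av$ when $v$ has finitely many non-zero coordinates, and hence for
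all $v\in V$. Thus $A$ is a cut-off.

Assume that a projection $P$ splits $(W,V)$, and fix $N\geq2$. We will show that
$\|P\|\geq N/2$, which is a contradiction since $N$ is arbitrary. For $l\leq N$ let
$\iota_l:H_{N,l}\to W$ be the natural inclusion and $\rho_l:W\to H_{N,l}$ the
coordinate map. Put $P_{il}=\rho_iP\iota_l$.
\bigskip

\noindent \textsc{Claim.} \textit{There exist
$\lambda_0,\dots,\lambda_N\in\{0,1\}$, with $\lambda_0=1$ and $\lambda_N=0$, such
that the operators $P_{ll}-\lambda_lI$ for $l\leq N$, and $P_{il}$ for $i\neq l$
and $(i,l)\neq(0,N)$, are strictly singular.}
\bigskip

\noindent \textit{Proof of the claim.} If $i\neq l$ and at least one of $i,l$ lies
strictly between $0$ and $N$, then $P_{il}$ is strictly singular by
Lemma \ref{antichain}.

The map $\iota_0$ takes values in $V$, so $P_{00}-I=\rho_0(P-I)\iota_0$ is
boundedly approximable. The map $\rho_N$ factors through $q$, so $P_{N0}$ and
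$P_{NN}$ are boundedly approximable. These three operators act on $G$, and they are
strictly singular by Lemma \ref{hi}(iv).

Finally let $0<l<N$, and consider
\[ S=(I-\iota_l\rho_l)P\iota_l:H_{N,l}\to W. \]
By Lemma \ref{antichain}, every coordinate of $S$ is strictly singular. Hence so is
$\Pi_MS$, where $\Pi_M$ is the natural projection onto $W_2\oplus\dots\oplus W_M$.
Suppose that $S$ is an isomorphism on an infinite-dimensional subspace $Y$. Then
every $\Pi_M$ is strictly singular on $S(Y)$. So we can choose unit vectors
$y_r\in S(Y)$ and integers $M_0<M_1<\dots$ with
\[ \|y_r-(\Pi_{M_{r+1}}-\Pi_{M_r})y_r\|<2^{-r-4}\qquad(r\in\nn). \]
The sequence $(y_r)_r$ is equivalent to the basis of $\ell_2$, which is impossible
because $Y$ is HI. Thus $S$ is strictly singular. From $P^2=P$ we get
$P_{ll}=P_{ll}^2+\rho_lPS$, and Lemma \ref{hi}(iii) provides $\lambda_l$.
\hfill $\lozenge$
\bigskip

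Choose $k<N$ with $\lambda_k=1$ and $\lambda_{k+1}=0$. If $k\geq1$, let $a_l=1$ for
all $l\leq N$. If $k=0$, let $a_l=1-l/N$. In both cases $a_k=1$, $0\leq a_l\leq1$
and $|a_{l+1}-a_l|\leq1/N$.

Let $0<\delta<1$. For each $l\leq N$ pick an infinite-dimensional subspace $Y_l$ of
$H_{N,l}$ on which the operators of the claim with second index $l$ have norm at
most $\delta$. By Lemma \ref{hi}(ii), there are a unit vector $h\in H$ and vectors
$h_l\in Y_l$ with $\|h_l-h\|<\delta$. The vector $w=\sum_{l\leq N}a_l\iota_lh_l$
satisfies
\[ \|w\|\leq1+\delta+N\big(\tfrac1N+2\delta\big)=2+(2N+1)\delta. \]
For $i\in\{k,k+1\}$ we have $\rho_iPw=\sum_la_lP_{il}h_l$. The one entry not
covered by the claim, $P_{0N}$, occurs here only if $k=0$, and then its coefficient
$a_N$ is zero. Therefore
\[ \|\rho_kPw-h_k\|\leq2(N+1)\delta\quad\text{and}\quad
\|\rho_{k+1}Pw\|\leq2(N+1)\delta. \]
By the definition of the norm of $W_N$,
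\[ \|Pw\|\geq N\|\rho_kPw-\rho_{k+1}Pw\|\geq N\big(1-(4N+5)\delta\big). \]
Letting $\delta\to0$, we obtain $\|P\|\geq N/2$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Proposition \ref{transfer} to the pair given by Proposition \ref{pair}.
\end{proof}


\section{The complexity of the class of spaces with a basis}

\subsection{Producing a basis}

The summand to be placed along the branches is described in the next lemma. It is
essentially due to W. Lusky \cite{Lu}, and its finite-dimensional part goes back
to A. Pe{\l}czy\'nski \cite{Pe} and to W. B. Johnson, H. P. Rosenthal and M. Zippin
\cite{JRZ}. We include a proof of the form that we need. For a sequence $(F_n)_n$
of spaces, $c_0(F_n)$ denotes their $c_0$-sum.

\begin{lem}\label{absorb}
Let $X\neq\{0\}$ be a separable space with the BAP. There exist finite-dimensional
spaces $F_n$, each with a monotone basis, such that $X\oplus c_0(F_n)$ has a basis.
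\end{lem}
\begin{proof}
Let $(R_n)_n$ be an approximating sequence on $X$ with $R_0\neq0$, and put
$G_n=R_0(X)+\dots+R_n(X)$. Let $\hat X$ be the space of convergent sequences
$(x_n)_n$ with $x_n\in G_n$, under the supremum norm. The limit map $\hat X\to X$
has kernel $c_0(G_n)$ and right inverse $x\mapsto(R_nx)_n$. So $\hat X$ is
isomorphic to $X\oplus c_0(G_n)$. The maps which stop a sequence at its $n$-th term
define an FDD of $\hat X$. Its $n$-th block consists of the sequences
$(0,\dots,0,g,g,\dots)$ with $n$ initial zeros and $g\in G_n$, and so is isometric
to $G_n$.

Fix $n$ and let $d=\dim G_n$. An Auerbach basis gives rank one projections
$p_1,\dots,p_d$ on $G_n$, of norm one, with sum $I$. Let $C_1,\dots,C_{d^2}$ be the
list $p_1/d,\dots,p_d/d$ repeated $d$ times. Its sum is $I$ and its partial sums
have norm at most $2$. Let $F_n=\prod_iC_i(G_n)$ with the norm
$\|(y_i)_i\|=\max_m\|\sum_{i\leq m}y_i\|$. The factors are one-dimensional and give
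a monotone basis of $F_n$. The operator $G_n\ni g\mapsto(C_ig)_i\in F_n$ has norm
at most $2$, and summation is a left inverse of norm at most $1$. Let $G_n'$ be the
kernel of the summation map. Then $F_n$ is $9$-isomorphic to
$G_n\oplus_\infty G_n'$.

The space $\hat X\oplus_\infty c_0(G_n')$ has an FDD whose blocks
$G_n\oplus_\infty G_n'$ have bases with constant at most $9$. Hence it has a basis.
It is isomorphic to $X\oplus c_0(G_n)\oplus c_0(G_n')$, and so to
$X\oplus c_0(F_n)$.
\end{proof}

\subsection{The reduction}

From now on $X$ is the space of Theorem B and $(F_n)_n$ is given by
Lemma \ref{absorb}. Let $U$ be the completion of the finitely supported families
$y=(y_t)_{t\in\bt}$, with $y_t\in F_{|t|}$, under the norm
\[ \|y\|=\sup\Big\{\Big(\sum_{t\in\mathcal{A}}\|y_t\|^2\Big)^{1/2}:
\mathcal{A}\subseteq\bt\text{ is an antichain}\Big\}. \]
The coordinate spaces form a $1$-unconditional FDD of $U$. For
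$\Gamma\subseteq\bt$ let $U_\Gamma$ be the closed span of the coordinate spaces
indexed by $\Gamma$. It is complemented in $U$.

\begin{lem}\label{treespace}
The following hold.
\begin{enumerate}
\item[(i)] Every $U_\Gamma$ has a basis, and $U^*$ is separable.
\item[(ii)] If $b$ is the set of initial segments of a point of $\nn^\nn$, then
$U_b$ is isometric to $c_0(F_n)$.
\item[(iii)] If $T\in\wf$, then $U_T$ is reflexive.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The blocks of the FDD of $U_\Gamma$ have monotone bases, so $U_\Gamma$ has a
basis. Disjointly supported vectors of $U$ satisfy
$\|\sum_iy^i\|^2\leq\sum_i\|y^i\|^2$. Hence the FDD of $U$ is shrinking.

(ii) An antichain meets $b$ in at most one node.

(iii) For $t\in\bt$ let $T_t=\{s\in T:t\sqsubseteq s\}$. The space
$U_{T_t\setminus\{t\}}$ has finite codimension in $U_{T_t}$, and it is the
$\ell_2$-sum of the spaces $U_{T_{t^\smallfrown i}}$, $i\in\nn$. So, if $U_{T_t}$
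is not reflexive, then $t\in T$ and $U_{T_{t^\smallfrown i}}$ is not reflexive for
some $i$. If $U_T$ were not reflexive, repeating this step from the root would give
an infinite branch of $T$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\xx=X\oplus U$, which we regard as a subspace of $C(2^\nn)$. Its dual is
separable. For $T\in\tr$ let
\[ X_T=X\oplus U_T. \]
This is a complemented subspace of $\xx$ with the BAP. If $X_T$ meets an open set
$O$, then $O$ contains a vector of $X\oplus U_\Gamma$ for some finite
$\Gamma\subseteq T$. So $\{T:X_T\cap O\neq\varnothing\}$ is open, and the map
$T\mapsto X_T$ is Borel.

Suppose that $T$ has an infinite branch $b$. By Lemma \ref{treespace}(ii), $X_T$ is
isomorphic to $\big(X\oplus c_0(F_n)\big)\oplus U_{T\setminus b}$. Both summands
have bases, by Lemmas \ref{absorb} and \ref{treespace}(i). Hence $X_T$ has a basis.
Suppose instead that $T\in\wf$. Then $U_T$ is reflexive, and $X_T$ fails the CBAP
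by Theorem B.

Thus $T\mapsto X_T$ reduces $\tr\setminus\wf$ to every class lying between $\bas$
and $\cbap$. Together with Lemma \ref{analytic}, this shows that $\bas$, $\fdd$ and
$\cbap$ are $\ana$-complete.
\end{proof}

\subsection{Consequences}

The first application follows by boundedness.

\begin{proof}[Proof of Theorem C]
The set $\{T\in\tr:X_T\notin\mathcal{C}\}$ is analytic. By Theorem A(1), it is
contained in $\wf$. So there is $\xi<\omega_1$ such that $X_T\in\mathcal{C}$ for
every $T\in\wf$ with $o(T)>\xi$. Each of these spaces has separable dual, has the
BAP and fails the CBAP. If we remove from $\mathcal{C}$ the isomorphism classes of
countably many such spaces, the remaining class is still co-analytic and still
contains $\bas$. The same argument then produces another one.
\end{proof}

The second application uses a diagonal argument in the style of Kleene's recursion
theorem.

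\begin{proof}[Proof of Proposition D]
Fix a Borel isomorphism between $\xx^\nn$ and $2^\nn$. The set $\mathcal{B}$ of
pairs $(T,y)\in\tr\times2^\nn$ such that $y$ corresponds to a basis of $X_T$ is
Borel.

Borel maps $\tr\to2^\nn$ are the same as Borel subsets of $\tr\times\nn$. By the
coding theorem for Borel sets (\cite{Ke}, 35.5), there are a co-analytic set
$D\subseteq2^\nn$, a list $(f_z)_{z\in D}$ of all these maps, and an analytic set
$\mathcal{G}$ such that, for $z\in D$, we have $(z,T,y)\in\mathcal{G}$ if and only
if $y=f_z(T)$. Hence the set
\[ C=\big\{(T,z):z\in D\text{ and }(T,f_z(T))\in\mathcal{B}\big\} \]
is co-analytic. Indeed, its second condition can be written as
$\forall y\,[(z,T,y)\in\mathcal{G}\Rightarrow(T,y)\in\mathcal{B}]$.

Enumerate $\bt$ as $(t_n)_n$ so that every node comes after its proper initial
segments. Then $|t_n|\leq n$. Through this enumeration we identify subsets of $\bt$
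with points of $2^\nn$. There is a tree $\Theta$ on $2\times2\times\nn$ such that
$(a,z)\in C$ if and only if the tree
\[ \Theta(a,z)=\big\{t\in\bt:(a{\restriction}|t|,\,z{\restriction}|t|,\,t)
\in\Theta\big\} \]
is well-founded. Whether $t_n\in\Theta(a,z)$ depends only on $a{\restriction}n$ and
$z{\restriction}n$. So, by recursion on $n$, for every $z\in2^\nn$ there is a
unique tree $T_z$ with $T_z=\Theta(T_z,z)$, and $z\mapsto T_z$ is continuous. By
construction,
\[ T_z\in\wf\iff(T_z,z)\in C. \]
If $(T_z,z)\in C$, then $X_{T_z}$ has a basis although $T_z\in\wf$, contrary to
Theorem A(2). Therefore, for every $z$, we have $(T_z,z)\notin C$ and $T_z$ is
ill-founded.

Let $K=\{T_z:z\in2^\nn\}$. This set is compact, and $X_T$ has a basis for every
$T\in K$. A Borel selection of bases on $K$ would extend to a Borel map on $\tr$,
equal to $f_z$ for some $z\in D$. Then $(T_z,z)\in C$, which we have just excluded.
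\end{proof}

\begin{rem}
(1) By the theorem of Casazza and Kalton quoted in the introduction, Theorem A also
shows that the class of separable spaces which have the metric approximation
property in some equivalent norm is $\ana$-complete.\\
(2) The spaces $X_T$ are not reflexive, and for $\fdd$ this is unavoidable. A
separable reflexive space has an FDD if and only if it has the $\pi$-property
\cite{JRZ}, and that condition is Borel \cite{Gh1}. Our argument does not decide
whether $\bas$ agrees with a Borel set on the class of reflexive spaces.
\end{rem}


\begin{thebibliography}{JRZ}

\bibitem[AD]{AD} S. A. Argyros and P. Dodos, \textit{Genericity and amalgamation of
classes of Banach spaces}, Adv. Math. 209 (2007), 666--748.

\bibitem[Be]{Be} S. F. Bellenot, \textit{The $J$-sum of Banach spaces}, J. Funct.
Anal. 48 (1982), 95--106.

\bibitem[Bo]{Bos} B. Bossard, \textit{A coding of separable Banach spaces. Analytic
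and coanalytic families of Banach spaces}, Fund. Math. 172 (2002), 117--152.

\bibitem[BB]{BB} B. M. Braga and K. Beanland, \textit{On the complexity of
complementably containing a given subspace}, arXiv:2612.05926.

\bibitem[Ca]{Ca} P. G. Casazza, \textit{Approximation properties}, in: Handbook of
the Geometry of Banach Spaces, Vol.~I, North-Holland, 2001, 271--316.

\bibitem[CK]{CK} P. G. Casazza and N. J. Kalton, \textit{Notes on approximation
properties in separable Banach spaces}, London Math. Soc. Lecture Note Ser. 158
(1990), 49--63.

\bibitem[De]{De} G. Debs, \textit{Effective properties in compact sets of Borel
functions}, Mathematika 34 (1987), 64--68.

\bibitem[Do1]{Do1} P. Dodos, \textit{Codings of separable compact subsets of the
first Baire class}, Ann. Pure Appl. Logic 142 (2006), 425--441.

\bibitem[Do2]{Do2} P. Dodos, \textit{Banach Spaces and Descriptive Set Theory:
Selected Topics}, Lecture Notes in Math. 1993, Springer, 2010.

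\bibitem[E]{E} P. Enflo, \textit{A counterexample to the approximation problem in
Banach spaces}, Acta Math. 130 (1973), 309--317.

\bibitem[FG]{FG} V. Ferenczi and G. Godefroy, \textit{Tightness of Banach spaces
and Baire category}, Theta Ser. Adv. Math., 2012.

\bibitem[FR]{FR} V. Ferenczi and C. Rosendal, \textit{Banach spaces without minimal
subspaces}, J. Funct. Anal. 257 (2009), 149--193.

\bibitem[Gh1]{Gh1} G. Ghawadrah, \textit{The descriptive complexity of the family
of Banach spaces with the $\pi$-property}, Arab. J. Math. 4 (2015), 35--39.

\bibitem[Gh2]{Gh2} G. Ghawadrah, \textit{The descriptive complexity of the family
of Banach spaces with the bounded approximation property}, Houston J. Math. 43
(2017), 395--401.

\bibitem[Go]{Go} G. Godefroy, \textit{Analytic sets of Banach spaces}, RACSAM 104
(2010), 365--374.

\bibitem[GK]{GK} G. Godefroy and N. J. Kalton, \textit{Approximating sequences and
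bidual projections}, Quart. J. Math. Oxford 48 (1997), 179--202.

\bibitem[GM]{GM} W. T. Gowers and B. Maurey, \textit{The unconditional basic
sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem[JRZ]{JRZ} W. B. Johnson, H. P. Rosenthal and M. Zippin, \textit{On bases,
finite dimensional decompositions and weaker structures in Banach spaces}, Israel
J. Math. 9 (1971), 488--506.

\bibitem[Ke]{Ke} A. S. Kechris, \textit{Classical Descriptive Set Theory},
Springer, 1995.

\bibitem[Ku]{Ku} O. Kurka, \textit{The isomorphism class of $c_0$ is not Borel},
Israel J. Math. 231 (2019), 243--268.

\bibitem[Li]{Li} J. Lindenstrauss, \textit{On James's paper ``Separable conjugate
spaces''}, Israel J. Math. 9 (1971), 279--284.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \textit{Classical Banach Spaces
I, II}, Springer, 1977 and 1979.

\bibitem[Lu]{Lu} W. Lusky, \textit{A note on Banach spaces containing $c_0$ or
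$C_\infty$}, J. Funct. Anal. 62 (1985), 1--7.

\bibitem[Pe]{Pe} A. Pe{\l}czy\'nski, \textit{Any separable Banach space with the
bounded approximation property is a complemented subspace of a Banach space with a
basis}, Studia Math. 40 (1971), 239--243.

\bibitem[Sz]{Sz} A. Szankowski, \textit{Subspaces without the approximation
property}, Israel J. Math. 30 (1978), 123--129.

\bibitem[Sza]{Sza} S. J. Szarek, \textit{A Banach space without a basis which has
the bounded approximation property}, Acta Math. 159 (1987), 81--98.

\end{thebibliography}

\end{document}
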